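\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RR}{\mathbb R}
\newcommand{\CP}{\mathbb CP}
\newcommand{\HP}{\mathbb HP}
\newcommand{\OP}{\mathbb OP}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Reversible Reeb flows over rank-one symmetric spaces]
{Infinitely many closed orbits for reversible Reeb flows over compact
rank-one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a simply connected compact rank-one symmetric space, and let
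$\Sigma\subset T^*M$ be a fiberwise star-shaped hypersurface invariant
under $p\mapsto-p$. We prove that the Reeb flow of $\Sigma$ has infinitely
many prime closed orbits. Neither convexity nor nondegeneracy is assumed.
For Riemannian metrics this is a theorem of Chen, Deng, and Zhang.
Our proof also gives rates. For all large $L$ there are at least
$c\log L/\log\log L$ distinct prime orbits of period at most $L$, and at
least $cL\log L$ closed orbits when iterates and homological multiplicities
are counted. We view the flow in a frame rotating with the periodic
geodesic flow of the symmetric metric. This produces spaces of polygons
which replace the length sublevels. We prove a uniform filling estimate
for these spaces and show that repeated doubling creates new homology
at a definite rate.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem and the role of convexity}

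The unit cotangent bundle of a Riemannian metric has fibers which are
convex and symmetric about the origin. Recent proofs that there are
infinitely many closed geodesics use both properties. Convexity provides
the length functional, and symmetry makes it invariant under reversal of
loops. Symmetry cannot be omitted: every simply connected compact rank-one
symmetric space carries irreversible Finsler metrics with finitely many
prime closed geodesics \cite{Katok,Ziller}. This paper shows that
convexity can be omitted.

Let $H:T^*M\setminus0\to(0,\infty)$ be smooth and positively homogeneous
of degree one in each fiber. The levels $\Sigma=\{H=1\}$ of such functions
are exactly the fiberwise star-shaped hypersurfaces. The Hamiltonian flow
$\varphi^a$ of $H$ commutes with dilations, preserves $p\,dq$, and restricts
to the Reeb flow on $\Sigma$. We call $H$ \emph{reversible} if it is invariant
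under $\iota(q,p)=(q,-p)$. Then $\iota\varphi^a\iota=\varphi^{-a}$.

A \emph{closed orbit} is a periodic orbit in $\Sigma$ together with a
positive period. It is \emph{prime} if that period is minimal. A closed
orbit and its image under $\iota$ are always counted once. Let $N(L)$ be
the number, possibly infinite, of prime closed orbits of period at most
$L$. For a Riemannian metric, $N(L)$ counts the distinct images of closed
geodesics of length at most $L$.

\subsection{The main statements}

\begin{theorem}\label{thm:main}
Let $M$ be diffeomorphic to $S^n$ $(n\ge2)$, $\CP^m$ $(m\ge1)$,
$\HP^m$ $(m\ge1)$, or $\OP^2$, and let $H$ be reversible. Then the Reeb
flow on $\Sigma$ has infinitely many prime closed orbits. More precisely,
there is $c>0$ such that
\[
 N(L)\ge c\,\frac{\log L}{\log\log L}\qquad\text{for all large }L.
\]
\end{theorem}

By lifting $H$, the same conclusion follows for every manifold finitely
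covered by one of these.

If $N(L)$ is always finite, every closed orbit is isolated and has a
\emph{multiplicity}, the dimension of its mod-two local cohomology; see
Section~\ref{sec:local}. The multiplicity is one for a nondegenerate orbit
and is bounded over the iterates of any prime orbit. Finitely many prime
orbits would therefore give a bounded count in the first assertion below.

\begin{theorem}\label{thm:growth}
In the setting of Theorem~\ref{thm:main}, suppose that $N(L)$ is finite
for every $L$. There are $c,D>0$ such that the following hold for all
large $L$.
\begin{enumerate}
\item For every $a\in(0,L)$ outside a set of measure at most $L^{1-c}$,
at least $c\log L$ closed orbits, counted with multiplicity, have period
in $[a-D,a+D]$.
\item At least $cL\log L$ closed orbits, counted with multiplicity, have
period at most $L$.
\item If all closed orbits are nondegenerate, the periods $\ell_i$ of the
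prime orbits satisfy $\sum_{\ell_i\le L}\ell_i^{-1}\ge c\log L$.
In particular $\limsup_{L\to\infty}N(L)/L>0$.
\end{enumerate}
\end{theorem}

\subsection{Relation to the Riemannian theorems and scope}

Infinitude for every Riemannian metric was proved for spheres in
\cite{OpenAI}, and for the manifolds of Theorem~\ref{thm:main} by Chen,
Deng, and Zhang \cite{CDZ}. It has since been extended to closed Riemannian
manifolds of dimension at least two with finite fundamental group
\cite{CDZ2,SC}. Those theorems concern geodesic flows and assert
infinitude only. We keep the manifolds of \cite{CDZ}, remove convexity,
and obtain growth bounds which include degenerate flows.

From \cite{CDZ} we quote the topology of the symmetric loop spaces,
in Section~\ref{subsec:algebra} and Theorem~\ref{thm:module}. The
doubling inequality, Proposition~\ref{prop:doubling}, is due to
\cite{OpenAI,CDZ}; we reprove it for a smaller symmetry group. Passing
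from based to free loops through a finite convex cover also follows
\cite{CDZ}. The filling estimates of those papers concern length and do
not apply here.

We do not treat Reeb flows over other simply connected manifolds, since
the construction needs a periodic geodesic flow. Nor do we claim that the
rates are optimal. One may expect quadratic growth of $N(L)$, and our
method does not reach it.

\subsection{Growth, Smith theory, and related work}

More is known for $M=S^2$. Hingston \cite{Hingston} proved prime-number
growth for Riemannian metrics, and Albach \cite{Albach} proved
$N(L)\ge L^{2-o(1)}$ for reversible Finsler metrics. Infinitude for
reversible Reeb flows over $S^2$ follows from \cite{CHHL1,CHHL2}: the only
other possibility is two orbits with irrational period ratio.

The combination of a Smith inequality with a uniform bound on bar lengths
comes from Shelukhin \cite{Shelukhin}. It was applied to Reeb flows by
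\c{C}ineli, Ginzburg, and G\"urel \cite{CGG}. Our polygons are related to
Chaperon's broken trajectories \cite{Chaperon} and to the kernels of
Guillemin, Kashiwara, and Schapira \cite{GKS}.
Proposition~\ref{prop:index} is an analogue of Givental's nonlinear Maslov
index \cite{Givental} and of the resonance theorems \cite{HR,COS}; it rests
on the Goresky--Hingston coproduct \cite{GH}. Bounding bar lengths by
multiplying with classes of a flow and of its inverse is an idea of
Kislev and Shelukhin \cite{KS}.

\subsection{Loop spaces and symmetries}

Coefficients are in $\F$. Write $n=\dim M=dm$, where the generator of
$H^*(M)$ has degree $d$; for a sphere, $m=1$. Put $\nu=n+d-2$, so that
$\nu\ge n$. Lengths and distances refer to the symmetric metric whose prime
geodesics have length one. Its geodesic flow $g^t$, generated by $|p|$
on $T^*M\setminus0$, satisfies $g^1=\mathrm{id}$.

Let $\Lambda=H^1(\RR/\mathbb Z,M)$, let $M\subset\Lambda$ be the constant
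loops, and let $\Omega=\Omega_q$ be the loops based at $q$. Set
\[
 (\rho\gamma)(t)=\gamma(-t),\quad(\tau\gamma)(t)=\gamma(t+\tfrac12),
 \qquad R=\langle\rho\rangle,\quad K=\langle\rho,\tau\rangle.
\]
Equivariant groups are Borel groups. We have $H^*(BK)=\F[w,v]$, where
$w,v$ is the basis of characters dual to $\rho,\tau$. Let
$h\in H^d_R(\Lambda)$ be the pullback of the generator of $H^*(M)$ under
evaluation at zero. For an $R$-invariant $X$ with
$M\subset X\subset\Lambda$, put
\[
 B=H_R^*(\Lambda,M),\qquad B_X=H_R^*(X,M),\qquad
 T(X)=\dim\operatorname{coker}(B\to B_X).
\]
When finite, $T(X)$ is also the dimension of the kernel of
$H^R_*(X,M)\to H^R_*(\Lambda,M)$. We call the classes of this kernel
\emph{transient}. Evaluation at zero makes these relative groups direct
summands of the absolute ones.

A homology class is \emph{visible} in a subspace if it is represented
there. A cohomology class is visible if its restriction is nonzero.
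The letter $C$ denotes large integers which may change from line to line.
They depend only on $H$ and the base point unless we say otherwise.

\subsection{The mechanism of the proof}

The isotopy $g^t\varphi^{\theta t}$ has Hamiltonian
$|p|+\theta H\circ g^{-t}$, whose levels are fiberwise convex when
$|\theta|$ is small. At an integer time $k$ it equals
$\varphi^{k\theta}$. In Section~\ref{sec:polygons} we use its short-time
wave fronts to define spaces $X(k,\theta)\subset\Lambda$. Their topology
changes only when $k\theta$ is a period, and
$X(2k,\theta)^\tau\cong X(k,\theta)$.

\emph{Uniform filling.} Sections~\ref{sec:based} and~\ref{sec:free} show
that transient classes of $X(k,\theta)$ die after a bounded increase of
the Reeb time. By Section~\ref{sec:local}, their number then bounds from
below the number of closed orbits with period near $k|\theta|$.

\emph{Gain under doubling.} The number of transient classes cannot
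decrease when $k$ is doubled. Section~\ref{sec:doubling} shows that, as
long as it stays constant, the delay with which certain global classes
become visible doubles too. These delays are bounded above. Unless closed
orbits pass over almost every point of $M$, a fixed proportion of them are
also bounded below. Hence the number increases at a positive proportion
of the doublings. Section~\ref{sec:proof} turns this into the two theorems.

\section{Polygon spaces in a rotating frame}\label{sec:polygons}

\subsection{The step functions}

We divide each unit of time into sixteen steps of size $\delta=1/16$.

\begin{lemma}\label{lem:steps}
There are $\theta_0>0$ and $0<c_0<C_0$, with $C_0\theta_0<1/2$, and
continuous functions $f_i:M\times M\to\RR$, $i\in\mathbb Z$, smooth near
$\{|f_i|\le\theta_0\}$, with the following properties for
$|\theta|\le\theta_0$.
\begin{enumerate}
\item $f_i(q,q')=\theta$ exactly when there is $x\in\Sigma$ with
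\[
 g^{(i-1)\delta}x=(q,p),\qquad g^{i\delta}\varphi^{\delta\theta}x=(q',p').
\]
The point $x$ is unique and depends smoothly on $(q,q')$, and
$\delta\,df_i=p'dq'-p\,dq$.
\item $f_{i+16}=f_i$ and $f_{1-i}(q',q)=f_i(q,q')$.
\item $\{\dist<\delta/2\}\subset\{f_i<\theta\}\subset
\{\dist<\delta(1+C_0|\theta|)\}$. If $\theta\ge0$, then also
$\{\dist<\delta(1+c_0\theta)\}\subset\{f_i<\theta\}$.
\item If $f_i(q,q')<\theta$, the same inequality holds for the ordered
ends of every subsegment of the shortest geodesic from $q$ to $q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formulas in (1) define a map $(x,\theta)\mapsto(q,q')$ on
$\Sigma\times\RR$. Both flows preserve the Liouville form, which has value
one on the Reeb field. Hence $p'dq'-p\,dq=\delta\,d\theta$ on
$\Sigma\times\RR$. At $\theta=0$ the map is a diffeomorphism onto
$\{\dist=\delta\}$, and there $p'dq'-p\,dq$ is a positive multiple of
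$d\dist$. So the map embeds $\Sigma\times[-2\theta_0,2\theta_0]$ for small
$\theta_0$. Let $f_i=\theta$ on this collar, and extend it by
$-2\theta_0$ inside and $2\theta_0$ outside. This proves (1). Since $df_i$
is a positive multiple of $d\dist$ along $\{\dist=\delta\}$, assertions
(3) and (4) hold once $\theta_0$ is small.

For (2), put
$\psi_i=g^{i\delta}\varphi^{\delta\theta}g^{-(i-1)\delta}$. Then
$\psi_{i+16}=\psi_i$, and $\iota\psi_i^{-1}\iota=\psi_{1-i}$ because
$\iota$ reverses both flows.
\end{proof}

\subsection{Words and their polygons}

A \emph{word} with $k=k(\alpha)\ge1$ \emph{turns} is a sequence
$\alpha=(\theta_1,\dots,\theta_{16k})$ in $(-\theta_0,\theta_0)$.
Its \emph{time} is $a(\alpha)=\delta\sum\theta_i$. Words are multiplied
by concatenation and ordered entrywise. A \emph{zero turn} is a turn whose
entries are all zero. An \emph{$\alpha$-polygon} is a sequence
$(q_0,\dots,q_{16k})$ in $M$ with
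\[
 f_i(q_{i-1},q_i)<\theta_i\qquad(1\le i\le16k).
\]
We view it as a broken geodesic on $[0,k]$, rescaled to $[0,1]$ when
necessary. By Lemma~\ref{lem:steps}(4), it remains an $\alpha$-polygon if
we stop it at any time and let it rest afterwards.

Let $X(\alpha)\subset\Lambda$ be the space of closed $\alpha$-polygons,
let $P_{qq'}(\alpha)$ be the space of those from $q$ to $q'$, and put
$\Omega(\alpha)=\Omega_q(\alpha)=P_{qq}(\alpha)$. For the word with $k$
turns and all entries $\theta$ we write $X(k,\theta)$ and
$\Omega(k,\theta)$; its time is $k\theta$. By Lemma~\ref{lem:steps}(2),
$X(\alpha)$ is $R$-invariant when $\alpha$ is a palindrome. The space
$X(2k,\theta)$ is $K$-invariant, and its $\tau$-fixed points are the doubles
of the loops in $X(k,\theta)$.

Call $a\in\RR$ a \emph{critical time} for closed polygons if $\varphi^a$
has a fixed point. Call it critical for polygons from $q$ to $q'$ if
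$\varphi^a$ sends a point of $\Sigma$ over $q$ to a point over $q'$.
In each case the critical times form a closed set. Other times are
\emph{regular}.

\begin{lemma}\label{lem:deform}
The following hold for closed polygons and for polygons with fixed ends.
\begin{enumerate}
\item If $\alpha\le\alpha'$ and all times in $[a(\alpha),a(\alpha')]$
are regular, the inclusion of polygon spaces is a homotopy equivalence.
\item Two words with the same number of turns and the same regular time
$a$ are joined by a zigzag of such inclusions, with times arbitrarily
close to $a$. Their polygon spaces have finite-dimensional homology.
\item Almost every time is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a polygon with $f_i\le\theta_i'$ for all $i$, and call $i$ active
if $f_i\ge\theta_i$. Suppose that $\sum c_i\,df_i=0$ there, with $c_i\ge0$
not all zero and $c_i=0$ for inactive $i$. At a free vertex $q_i$ this
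reads $c_ip'=c_{i+1}p$, where $p'$ and $p$ are the covectors assigned to
the incoming and outgoing edges. Both lie on the star-shaped hypersurface
$g^{i\delta}\Sigma$. Thus all $c_i$ are equal, all indices are active, and
the covectors match. The points $x_i\in\Sigma$ of successive edges then
satisfy $x_{i+1}=\varphi^{\delta f_i}x_i$. Since $g^k=\mathrm{id}$, the
time $\delta\sum f_i\in[a(\alpha),a(\alpha')]$ is critical.

Under the hypothesis of (1) there is no such relation. Hence at each of
these polygons some tangent vector strictly decreases every active $f_i$.
A partition of unity gives a vector field with this property on the compact
set where some index is active. Its flow preserves both polygon spaces and
carries the larger into the smaller in bounded time. This proves (1).

For (2), subdivide the segment between the two words finely, and include
consecutive words in their entrywise maximum. Lowering all entries of a
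word slightly gives a homotopy equivalent, relatively compact subspace.
This proves finite dimensionality.

For (3), the equations $f_i=\theta_i$, $i\ge2$, are independent and define
a manifold of polygons. Every critical time near $a(\alpha)$ is a critical
value of $\delta\sum f_i$ on it. Apply Sard's theorem.
\end{proof}

\section{Estimates on based polygon spaces}\label{sec:based}

The aim of this section is Proposition~\ref{prop:based}, which controls
when classes of $\Omega(k,\theta)$ appear and when they die. We first
locate the global classes. We then use a word of nearly opposite time to
compare $\Omega(k,\theta)$ with a sublevel of the symmetric metric.

\subsection{Pontryagin classes and the cut}\label{subsec:algebra}

We use the following facts \cite[Sections~13--14]{GH},
\cite[Section~2.3]{CDZ}. The Pontryagin algebra $H_*(\Omega)$ is
commutative, with basis
\[
 y^r\ (r\ge0),\qquad uy^{r-1}\ (r\ge1),\qquad |u|=d-1,\quad|y|=\nu.
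\]
These classes have distinct degrees. The cap product with the dual of $u$
sends $uy^r$ to $y^r$, so $y^r$ is visible wherever $uy^r$ is. The homology
of the space $\Omega^{<b}$ of loops shorter than $b$ injects into
$H_*(\Omega)$. Its image is spanned by the displayed classes with $r<b$.
For $\delta'<2\delta$, sampling at equal arclength identifies
$\Omega^{<N\delta'}$, up to homotopy, with the based polygons having $N$
edges shorter than $\delta'$.

Choose $q^*$ at distance $\delta$ from $q$, and let $O$ be the ball of
radius $\delta/2$ about it. For $Z\subset\Omega$ put
$S_Z=\{(\gamma,t)\in Z\times[0,1]:\gamma(t)\in O\}$. Crossing with the
interval and capping with the pullback of the generator of
$H^n(O,O\setminus q^*)$ gives a natural map
$H_j(Z)\to H_{j+1-n}(S_Z)$. Splitting $\gamma$ at $t$, and closing both
pieces by the shortest geodesic between $\gamma(t)$ and $q$, maps $S_Z$ to
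$\Omega\times\Omega$. For $Z=\Omega$ the composite $\vee$ is a form of
the Goresky--Hingston coproduct.

\begin{lemma}\label{lem:cut}
We have $\vee(y^r)=\sum_{i+j=r-1}(y^i\otimes uy^j+uy^i\otimes y^j)$.
\end{lemma}

\begin{proof}
A concatenation is at $q\notin O$ at its junction. Hence
$\vee(xx')=\vee(x)(1\otimes x')+(x\otimes1)\vee(x')$, and we may assume
$r=1$. By degree, $\vee y$ is a combination of $1\otimes u$ and
$u\otimes1$. Let $\Pi$ be the contractible space of paths ending at $q$,
and let $\Pi^\circ$ consist of those not starting at $q^*$. The map
$(\gamma,t)\mapsto\gamma|_{[t,1]}$ identifies the coefficient of
$1\otimes u$ with the image of $y$ under
\[
 H_\nu(\Omega)\longrightarrow H_\nu(\Pi^\circ)
 \cong H_{\nu+1}(\Pi,\Pi^\circ)\cong H_{d-1}(\Omega).
\]
In the Serre spectral sequence of $\Pi^\circ\to M\setminus q^*$, the
class $y$ can be hit only from
$H_{ld}(M\setminus q^*)\otimes H_{\nu+1-ld}(\Omega)$ with $1\le l<m$.
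These groups vanish because $d-1<\nu+1-ld<\nu$. So the coefficient is one.
Paths starting at $q$ give the other coefficient.
\end{proof}

\subsection{The index of a word}

Let $I(\alpha)$ be the largest $r$ such that $y^r$ is visible in
$\Omega(\alpha)$.

\begin{proposition}\label{prop:index}
There is $\kappa>0$, with $\kappa\theta_0\le1/2$, such that every word with
$k$ turns and time $a$ satisfies $I(\alpha)\le k+\kappa a$. If
$|a|\le\theta_0k/2$, then also $I(\alpha)\ge k+\kappa a-C$.
\end{proposition}

\begin{proof}
Lowering all entries slightly does not change $I(\alpha)$. By
Lemma~\ref{lem:deform}, it therefore depends only on $k$ and $a$; write it
as $I(k;a)$. It is nondecreasing in $a$ and, by concatenation,
superadditive in $(k,a)$. Lemma~\ref{lem:steps}(3) gives
\begin{equation}\label{eq:crude}
 I(k;a)\le\tfrac32k,\qquad I(k;0)=k-1,\qquad
 I(k;a)\ge k+c_0a-1\quad(a\ge0).
\end{equation}

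We claim that
\begin{equation}\label{eq:sub}
 I(k+k';a+a')\le I(k+1;a)+I(k'+1;a')+2.
\end{equation}
Take words $\alpha,\alpha'$ with these data and put
$Z=\Omega(\alpha\alpha')$, with loops parametrized by $[0,k+k']$. Cover
$S_Z$ by $S_1=\{t<k+\delta\}$ and $S_2=\{t>k-\delta\}$. On $S_1$, the
first piece of the cut is homotopic to the map which stops $\gamma$ at time
$\min(t,k)$ and returns to $q$ during an added zero turn. So the dual of
$y^i$ pulls back to zero on $S_1$ if $i>I(k+1;a)$. In the same way the
dual of $uy^j$, pulled back by the second piece, vanishes on $S_2$ if
$j>I(k'+1;a')$. The cup product of the two pullbacks is then zero on
$S_Z$. By Lemma~\ref{lem:cut}, $y^{i+j+1}$ is not visible in $Z$.
This proves \eqref{eq:sub}.

It follows that $I^+(k;a)=I(k+2;a)+2$ is subadditive. After halving its
edges, a polygon for two zero turns fits in any four turns. Hence
\[
 I(jk;ja)\le I(jk+2;ja)\le I\bigl((j+4)k;(j+4)a\bigr).
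\]
Thus $I(jk;ja)/j$ and $I^+(jk;ja)/j$ have a common limit $\bar I(k;a)$,
and $I\le\bar I\le I^+$. The function $\bar I$ is both subadditive and
superadditive, and it is monotone in $a$, so it is linear. By
\eqref{eq:crude}, $\bar I=k+\kappa a$ with
$c_0\le\kappa\le1/(2\theta_0)$. For $k\ge5$ and $|a|\le\theta_0k/2$ we
get $I(k;a)\ge\bar I(k-2;a)-2$. Smaller $k$ are absorbed in $C$.
\end{proof}

From now on we write
\[
 \mu=1/\kappa,\qquad \chi=\chi(\theta)=\nu(1+\kappa\theta)
 \in[\nu/2,3\nu/2].
\]

\subsection{Uniform fillings}

In this subsection paths carry a positive duration, so that concatenation
is associative. The first lemma says that words of small positive time
behave like the symmetric metric. The second allows us to cancel a power
of $y$ at a bounded cost.

\begin{lemma}\label{lem:small}
There is $\varepsilon_0>0$ such that, if $\alpha$ has $k$ turns and
$0<a(\alpha)<\varepsilon_0$, then $H_*(\Omega(\alpha))$ maps
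isomorphically onto $H_{\le k\nu}(\Omega)$.
\end{lemma}

\begin{proof}
Reeb orbits project to immersed curves, since $\langle p,\dot q\rangle=1$.
So all small positive times are regular for based polygons. We may thus
assume that all entries equal $\theta=a/k$. The inclusion
$\Omega(k,\theta)\subset\Omega(k,C_0\theta/c_0)$ is a homotopy equivalence
for small $a$. It factors through the polygons with edges shorter than
$\delta(1+C_0\theta)$, which model $\Omega^{<k+C_0a}$. Also
$\Omega(k,\theta)$ contains the model of $\Omega^{<k+c_0a}$. The claim
follows when $C_0\varepsilon_0<1$.
\end{proof}

Given a map $e:Z\to M$ and $0<b\le\infty$, let $Z^b$ be the space of
pairs $(z,\omega)$, where $\omega$ is a path from $e(z)$ to $q$ shorter
than $b$. Right multiplication by a cycle representing $y^j$ in
$\Omega^{<j+1}$ defines a chain map
\[
 m_j:C_*(Z^\infty,Z^b)\longrightarrow C_{*+j\nu}(Z^\infty,Z^{b+j+1}).
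\]

\begin{lemma}\label{lem:cancel}
A homology class killed by $m_j$ vanishes in $H_*(Z^\infty,Z^{b+C})$.
Here $C$ is independent of $Z$, $b$, and $j$.
\end{lemma}

\begin{proof}
Let $Q^b(Z)$ be the homology of the mapping cone of $m_j$. It suffices to
show that $Q^b(Z)\to Q^{b+C}(Z)$ is zero. For $Z=\{q\}$, the group
$H_*(\Omega,\Omega^{<b})$ has basis $y^r,uy^{r-1}$ with $r\ge b$. So $m_j$
is onto in homology, its kernel dies at level $b+1$, and $C=1$ works.

Suppose next that $e(Z)$ lies in a small convex ball. Choose paths of length
at most one from $q$ to $e(z)$, continuously in $z$. Prefixing these paths
or their reverses gives maps between $Z^\infty$ and $Z\times\Omega$ which
add at most one to the length. The homotopy cancelling the two prefixes
adds at most two. All of these commute with right multiplication. By the
K\"unneth formula, $Q^b(Z)\to Q^{b+3}(Z)$ factors through the zero map
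$H_*(Z)\otimes Q^{b+1}(\{q\})\to H_*(Z)\otimes Q^{b+2}(\{q\})$.

In general, pull back a fixed finite cover of $M$ by such balls. By the
Mayer--Vietoris sequence, the property passes from two open sets and their
intersection to their union, with the sum of the constants.
\end{proof}

We include $\Omega(k,\theta)$ in $\Omega(k+1,\theta)$ by resting at $q$
during the last turn.

\begin{proposition}\label{prop:based}
Let $|\theta|\le\theta_0/4$ and $k\ge1$.
\begin{enumerate}
\item The kernel of $H_*(\Omega(k,\theta))\to H_*(\Omega)$ maps to zero
in $H_*(\Omega(k+C,\theta))$.
\item The map $H_j(\Omega(k,\theta))\to H_j(\Omega)$ is zero for
$j>\chi k+C$ and onto for $j<\chi k-C$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\alpha$ and $\beta$ be the words with $k$ turns and constant
entries $\theta$ and $-\theta+\varepsilon/k$. Choose
$0<\varepsilon<\min(\varepsilon_0,\theta_0/4)$ so that
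$k\theta+\varepsilon$ is regular for based polygons. Put $r=I(\alpha)$ and
$r'=I(\beta)$. Proposition~\ref{prop:index} and Lemma~\ref{lem:small} give
\[
 2k-C\le r+r'\le2k.
\]
Represent $y^r$ in $\Omega(\alpha)$ and $y^{r'}$ in $\Omega(\beta)$.

A class in the kernel is $\partial x$ for some
$x\in H_*(\Omega,\Omega(\alpha))$. The product $xy^{r'}$ lies in
$H_*(\Omega,\Omega(\alpha\beta))$, which is $H_{>2k\nu}(\Omega)$ by
Lemma~\ref{lem:small}. Every element of this group is a multiple of
$y^{r'}$. After subtracting an absolute class from $x$, we may therefore
assume $xy^{r'}=0$. Then
\[
 x\,(y^{r'}y^r)=0\quad\text{in }H_*(\Omega,\Omega(\alpha\beta\alpha)).
\]
Let $\sigma$ be the constant word with $2k$ turns and time $\varepsilon$.
The times $\varepsilon$ and $k\theta+\varepsilon$ are regular. So a fine
zigzag from $\beta\alpha$ to $\sigma$ consists of homotopy equivalences,
and it still does after $\alpha$ is prefixed to each word. Inclusions
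commute with concatenation. Hence $xy^{r+r'}=0$ in
$H_*(\Omega,\Omega(\alpha\sigma))$, where $y^{r+r'}$ is now represented in
$\Omega(\sigma)\subset\Omega^{<2k+1}$. Its class in the homology of the
last space does not depend on the representative.

Let $Z$ be the space of $\alpha$-polygons starting at $q$, with $e$ the end
point. Stopping contracts $Z$, so concatenation $Z^\infty\to\Omega$ is a
homotopy equivalence. We have maps $\Omega(\alpha)\to Z^b$, by appending a
constant path, and $\Omega(\alpha\sigma)\to Z^{2k+1}$. Since
$r+r'\ge2k-C$, the image of $x$ in $H_*(Z^\infty,Z^C)$ is killed by
$m_{r+r'}$. By Lemma~\ref{lem:cancel} it vanishes after $C$ is enlarged.
Thus $\partial x$ dies in $Z^C$. Sampling $\omega$ at equal arclength maps
$Z^C$ to $\Omega(k+2C,\theta)$ and extends the inclusion of
$\Omega(k,\theta)$. This proves (1).

(2) The vanishing follows from Proposition~\ref{prop:index}, since $y^r$
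is visible wherever $uy^r$ is. For surjectivity, put
$k'=\lfloor r/(1+\kappa\theta)\rfloor$. Some $y^i$ with $r-C\le i\le r$ is
visible after $k'$ turns. The classes $y^{r-i}$ and $uy^{r-i}$ are visible
after a bounded number of turns. So $y^r$ and $uy^r$ are visible in
$\Omega(k'+C,\theta)$.
\end{proof}

\subsection{A strict inequality}

The next lemma will supply the lower bound for the delays. It says that
the inequality of Proposition~\ref{prop:index} cannot be nearly sharp at
both times $\mu$ and $-\mu$.

\begin{lemma}\label{lem:strict}
Suppose that only finitely many closed orbits have period $\mu$. Then there
is $\eta>0$ for which no two words $\alpha_+,\alpha_-$ satisfy
\[
 a(\alpha_\pm)\le\pm\mu+2\eta,\qquad
 y^{k(\alpha_\pm)\pm1}\text{ is visible in }\Omega_q(\alpha_\pm)
 \text{ for every }q\in M.
\]
\end{lemma}

\begin{proof}
Suppose that such words exist for every $\eta$. The homology of the space
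of paths from $q$ to $q'$ is a free left $H_*(\Omega_q)$-module on the class
of a point. For $j=0,1$ put
\[
 a_j(q,q')=\inf\{a(\alpha):y^{k(\alpha)+j}
 \text{ is visible in }P_{qq'}(\alpha)\}.
\]
One zero turn suffices to travel between $q$ and $q'$. So these numbers are
finite, by Proposition~\ref{prop:index} at the base point $q$.
Concatenation with $\alpha_\pm$ gives $a_1=a_0+\mu$.

Each $a_j$ is a critical time for polygons from $q$ to $q'$. Otherwise all
times in $[a_j-\varepsilon,a_j+\varepsilon]$ are regular for some
$\varepsilon<\theta_0$. Take a word in the infimum of time less than
$a_j+\varepsilon/2$. Prefix one turn with a very small positive constant
entry, in which $y$ is visible. Then lower the entries of this turn by
$\varepsilon$. Lemma~\ref{lem:deform} shows that the class is still visible,
at a time less than $a_j$. This is impossible.

Thus any two points are joined by two Reeb chords whose times differ by
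$\mu$. Consider the map $\Sigma\times\RR\to M\times M$ sending $(x,a)$ to
the base points of $x$ and $\varphi^ax$. Its regular points are covered by
countably many local inverses. On each of them the time is a smooth
function $t_i(q,q')$ with $dt_i=p'dq'-p\,dq$. By Sard's theorem, almost
every $(q,q')$ lies in one of the sets $\{t_i-t_l=\mu\}$. At almost every
point of such a set, $dt_i=dt_l$. The two chords then have the same initial
and final covectors, so they lie on an orbit of period $\mu$.
Consequently such orbits pass over almost every $q$. As $n\ge2$, there are
infinitely many of them.
\end{proof}

\section{Passing from based polygons to closed polygons}\label{sec:free}

We need the filling estimate in $R$-equivariant homology. To obtain it we
regard a loop as two paths with the same ends, interchanged by reflection.
Call $\theta$ \emph{generic} if every $k\theta$, $k\ge1$, is regular both
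for closed polygons and for polygons based at $q$. Almost every $\theta$ is
generic. Put $\theta_1=c_0\theta_0/(4C_0)$.

\begin{proposition}\label{prop:free}
There are integers $C,D$ with the following properties, for generic $\theta$
with $|\theta|\le\theta_1$ and even $k\ge C$.
\begin{enumerate}
\item Every nonzero class in $B^j$ with $j<\chi k-C$ is visible on
$X(k,\theta)$.
\item There is a palindrome $\alpha$ with $k$ turns, entries greater than
$\theta$, and regular time less than $k\theta+D$, such that every transient
class of $X(k,\theta)$ vanishes in $H^R_*(X(\alpha),M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A model with two paths.}
For an integer $b\ge0$, let $P_b$ be the space of pairs $(x,t)$ with
$t\ge0$ and $x=(x_i)_{i\ge-16b}$, where $f_i(x_{i-1},x_i)<\theta$ for all
$i$ and $x_i$ is constant for $i\delta\ge t$. Resting during an initial turn
includes $P_b$ in $P_{b+1}$. The two ends define a map to $M\times M$. Put
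\[
 L_b=P_b\times_{M\times M}P_b,\qquad L_b^a=\{t+t'<a\}\subset L_b,
\]
and let $R$ interchange the factors $(x,t)$ and $(x',t')$.

Following $x$ and then $x'$ backwards gives an $R$-map $L_b\to\Lambda$.
It is a weak equivalence. Indeed, a compact family in $P_b$ can be deformed,
with fixed ends, to polygons with edges shorter than $\delta/2$. Starting
from the last edge, delay the short edges already produced by two steps and
trisect the current one. Short edges satisfy every constraint and their
number is unrestricted, so the usual broken-geodesic approximation applies.

There are also $R$-maps
\begin{equation}\label{eq:models}
 X(k,\theta)\longrightarrow L_0^{k+1},\qquad
 L_b^{k-1}\longrightarrow X(k+2b,\theta),
\end{equation}
compatible up to equivariant homotopy with the maps to $\Lambda$. The first
takes the two halves of a polygon. The second gives the polygon on
$[-b,k+b]$ whose $i$th vertex is $x_i$ for $i\delta\le k-t'$ and
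$x'_{16k-i}$ for $i\delta\ge t$.

\emph{Two vanishing properties.}
For a chain complex $V$ of $\F[R]$-modules, put
$V_{hR}=\mathcal E\otimes_RV$ and
$V^{hR}=\operatorname{Hom}_R(\mathcal E,V)$, where $\mathcal E$ is a free
resolution of $\F$. Both functors are exact and preserve
quasi-isomorphisms. The first preserves lower bounds on homological degree,
and the second preserves upper bounds.

For an open set $O\subset M\times M$, let $V_b^a\subset V_b$ be the singular
chains of the parts of $L_b^a\subset L_b$ over $O$. Call $O$ \emph{good}
if for each $b$ there is $C$, independent of $\theta,a,j$, such that the
following maps are zero:
\begin{align}
 H_j\bigl((V_b/V_b^a)_{hR}\bigr)&\longrightarrow
 H_j\bigl((V_{b+C}/V_{b+C}^{a+C})_{hR}\bigr)
 &&(j<\chi a-C),\label{eq:low}\\
 H_j\bigl((V_b^a)^{hR}\bigr)&\longrightarrow
 H_j\bigl((V_{b+C}^{a+C})^{hR}\bigr)
 &&(j>\chi a+C).\label{eq:high}
\end{align}
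If $O$, $O'$, and $O\cap O'$ are good, so is $O\cup O'$. In the
Mayer--Vietoris sequence, one increase of $(b,a)$ kills the connecting image
of a class. The class then comes from $O$ and $O'$, and a second increase
kills it. To show that $M\times M$ is good, it therefore suffices to treat
a product $O$ of two small convex sets.

\emph{Products of convex sets.}
Let $\Omega_b\subset P_b$ be the fiber over $(q,q)$. Join the ends of $x$
and $x'$ to $q$ through fixed points of the two convex sets, by paths of
bounded length and speed less than $1/2$. The initial path is run before
time $-b$, and the final paths after $t+1$ and $t'+1$. This maps the part
of $L_b$ over $O$ to $\Omega_{b+C}\times\Omega_{b+C}$. Attaching paths back
to the two fixed points returns to the part of $L_{b+2C}$ over $O$.
Shrinking the added paths deforms the composite to the inclusion. These maps
and this homotopy are equivariant and raise $t+t'$ by a bounded amount.
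So it is enough to prove \eqref{eq:low} and \eqref{eq:high} for
$\Omega_b\times\Omega_b$, with $b$ held fixed.

For an integer $a\ge1$, the space $\Omega_b^a=\{t<a\}$ is homotopy equivalent
to $\Omega(a+b,\theta)$ and has finite-dimensional homology. Apply the
normal form for filtered complexes \cite{Barannikov} and
Proposition~\ref{prop:based}. The chains of $\Omega_b$ are filtered homotopy
equivalent to $A\oplus A'$ of the following form. The complex
$A=H_*(\Omega)$ has zero differential, and its class of degree $j$ has
filtration within $C$ of $j/\chi$. The complex $A'$ is a sum of acyclic
complexes on two generators whose filtrations differ by at most $C$.

The shuffle map commutes with interchange of factors. By the K\"unneth and
Mayer--Vietoris theorems, it gives an equivariant quasi-isomorphism from
level $a$ of $(A\oplus A')^{\otimes2}$ to the chains of
$\bigcup_{i+i'=a}\Omega_b^i\times\Omega_b^{i'}$. This union lies between
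$\{t+t'<a-2\}$ and $\{t+t'<a\}$. A bounded change of filtration does not
affect our claim, so we may give the two generators of each summand of
$A'$ the same filtration. The summands of the square which involve $A'$ are
then acyclic at every level. Level $a$ of $A\otimes A$ lies in degrees at
most $\chi a+C$, and the quotient lies in degrees at least $\chi a-C$.
This proves both vanishings. Hence $M\times M$ is good.

\emph{Consequences for closed polygons.}
By \eqref{eq:low}, every class in $H_j^R(\Lambda)$ with $j<\chi a-C$ comes
from $L_C^{a+C}$. Together with \eqref{eq:models}, this proves (1).

Next consider the composite
\begin{equation}\label{eq:rest}
 X(k,\theta)\longrightarrow L_0^{k+1}\subset L_C^{k+2C-1}
 \longrightarrow X(k+4C,\theta).
\end{equation}
It inserts $2C$ turns of rest at each of the two vertices fixed by $R$.
We claim that it kills all transient classes if $C$ is large. The source
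and target are finite-dimensional $R$-manifolds whose fixed sets deformation
retract to $M$. Their chains relative to $M$ are therefore quasi-isomorphic
to bounded complexes of free $\F[R]$-modules. For such a complex, the natural
norm map $V_{hR}\to V^{hR}$ is a quasi-isomorphism. So \eqref{eq:high}
proves the claim in degrees $j>\chi k+C_1$, for some constant $C_1$.
In the other degrees, choose $a=k+O(1)$ so that \eqref{eq:low} applies in
degree $j+1$. A transient class maps to a boundary from
$H^R_{j+1}(L_0,L_0^a)$, and \eqref{eq:low} kills it.

\emph{Exchanging turns for Reeb time.}
Choose an integer $k_1$ with
\[
 (1+C/k_1)(1+C_0\theta_1)\le1+c_0\theta_0/2,
\]
and assume $k\ge4k_1$. Let $\alpha$ have entries $\theta_0/2$ within $k_1$
turns of the two fixed vertices, and $\theta$ elsewhere. About each fixed
vertex, rescale the time interval $[-k_1-C,k_1+C]$ linearly to
$[-k_1,k_1]$ and sample at the multiples of $\delta$. By
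Lemma~\ref{lem:steps}(3), this is an $R$-map
$X(k+4C,\theta)\to X(\alpha)$. Its composite with \eqref{eq:rest} samples a
polygon after an odd change of time which fixes $\pm k_1$ and has Lipschitz
constant $1+C/k_1$. Interpolating this change of time with the identity
gives an equivariant homotopy to the inclusion. Finally, raise all entries
of $\alpha$ slightly so that its time is regular. Any integer
$D>4k_1\theta_0+1$ satisfies (2).
\end{proof}

\section{Equivariant cohomology and doubling}\label{sec:doubling}

This section does not involve $H$. Its main result,
Corollary~\ref{cor:gain}, says when doubling must create a new transient
class.

\subsection{The reflection module}

Let $Z_s\subset\Lambda$ be the set of loops of energy less than
$(s+\frac12)^2$. The critical manifold of length $s$ is the unit tangent
bundle. It is Morse--Bott of index $s\nu-n+1$, and $R$ acts on it freely
with quotient $P(TM)$. The ring $\mathcal R=H^*(P(TM))$ is free over
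$\F[h]/(h^{m+1})$ on $1,w,\dots,w^{n-1}$, and $w^n\in h\mathcal R$.

\begin{theorem}[{\cite[Proposition~4.1, Theorem~5.1, and their proofs]{CDZ}}]
\label{thm:module}
There are classes $\xi_s\in B^{s\nu-n+1}$ such that
$B=\bigoplus_{s\ge1}\mathcal R\xi_s$ as an $\F[w,h]$-module. The restriction
$B\to B_{Z_s}$ is onto, has kernel $\bigoplus_{r>s}\mathcal R\xi_r$, and
sends $\xi_s$ to the image of the Thom class of the $s$th negative bundle.

Let $E$ be the sum of the even summands. The sum of the odd summands is
$W\oplus hW$ for a graded subspace $W$. Every class in $W\oplus E$ lifts to
$H^*_{O(2)}(\Lambda,M)$. Every class in $W$ has a lift killed by a power of
the second Stiefel--Whitney class $U\in H^2(BO(2))$.
\end{theorem}

The summand $\mathcal R\xi_s$ lies in degrees from $s\nu-n+1$ to $s\nu+n$.
Since $\nu\ge n$, distinct even summands share no degree. The top class
\[
 \Theta_s=h^mw^{n-1}\xi_s\in B^{s\nu+n}
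\]
is killed by $w$ and by $h$.

Let $z_s\in H^{s\nu}(\Omega)$ be dual to $y^s$, and let
$\jmath:\Omega\to\Lambda$ be the inclusion, with Gysin map $\jmath_!$.
Since $h^m$ is pulled back from the class dual to a point,
$\Theta_s=\jmath_!\jmath^*(w^{n-1}\xi_s)$. The class
$\jmath^*(w^{n-1}\xi_s)$ is killed by $w$, because $\jmath^*h=0$. It is
therefore a transfer from $H^{s\nu}(\Omega)$, and
\begin{equation}\label{eq:top}
 \Theta_s=\jmath_!\tr_1^Rz_s=\tr_1^R\jmath_!z_s.
\end{equation}
Evaluation at zero is a submersion on $X(k,\theta)$, so naturality of the
Gysin map gives
\begin{equation}\label{eq:visible}
 \Theta_s\text{ visible on }X(k,\theta)\ \Longrightarrow\
 y^s\text{ visible in }\Omega_q(k,\theta)\text{ for every }q.
\end{equation}

\subsection{The doubling inequality}

Let $X$ be either $X(2k,\theta)$ with $\theta$ generic, or $Z_{2s}$.
Let $X'$ be the space of loops whose doubles lie in $X$. Thus
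$X'=X(k,\theta)$ or $X'\simeq Z_s$. Restriction to $R$ and restriction to
$X^\tau\cong X'$ give maps
\[
 \res:H_K^*(X,M)\to B_X,\qquad\fix:H_K^*(X,M)\to B_{X'}[v].
\]
We use the same names for $X=\Lambda$. The class $U$ restricts to
$v(v+w)$, which acts injectively on $B[v]$. So every class in $W\oplus E$
has a $K$-lift, and every class in $W$ has one in the kernel of $\fix$.
Write $W_X$ and $E_X$ for the images of $W$ and $E$ in $B_X$.

\begin{proposition}[after \cite{OpenAI,CDZ}]\label{prop:doubling}
We have $T(X')\le T(X)<\infty$. If $T(X')=T(X)$, then
$\res(\ker\fix)=W_X$, and multiplication by $h$ is injective on $W_X$.
\end{proposition}

\begin{proof}
The space $X$ is a finite-dimensional $K$-manifold, or retracts
equivariantly to one by broken geodesics. Both $X$ and $X^\tau$ have
finite-dimensional cohomology. The sets $X^\rho$, $X^{\rho\tau}$, and $X^K$
consist of paths traversed back and forth, and they deformation retract to
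$M$. Hence $B_X$ and $B_{X'}$ are finite dimensional. The group $K$ acts
freely outside $X^\tau\cup X^\rho\cup X^{\rho\tau}$, and any two of these
sets meet in $X^K$. So $H_K^*(X,X^\tau)$ is finite dimensional too.

Thus $\fix$ has finite-dimensional kernel and cokernel. It follows that
$\mathcal H=H_K^*(X,M)$ is a finitely generated graded $\F[v]$-module of
rank $\dim B_{X'}$, with torsion submodule $\mathcal T=\ker\fix$. Let $t$
be the number of cyclic summands of $\mathcal T$. The Gysin sequence
\[
 0\longrightarrow\mathcal H/v\mathcal H\xrightarrow{\res}B_X
 \longrightarrow\ker(v|_{\mathcal H})\longrightarrow0
\]
gives
\begin{equation}\label{eq:ranks}
 \dim\res\mathcal T=t,\qquad\dim\res\mathcal H=\dim B_{X'}+t,\qquad
 \dim B_X=\dim B_{X'}+2t.
\end{equation}
Since $W_X\subset\res\mathcal T$, the number $J=t-\dim W_X$ is nonnegative.

Let $V,V'$ be the dimensions of the images of $B$ in $B_X,B_{X'}$. Let
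$\mathcal I$ be the image of $H_K^*(\Lambda,M)$ in $B_{X'}[v]$. Its
coefficients lie in the image of $B$, so it is free of rank at most $V'$.
Taking $K$-lifts defines a linear map $E\to\mathcal I/v\mathcal I$, whose
kernel has codimension at most $V'$. A class in this kernel has a lift
vanishing on $X^\tau$. Its image in $B_X$ therefore lies in
$\res\mathcal T$. Consequently $V\le\dim(W_X+hW_X)+J+V'$, and
\[
 T(X)-T(X')=2t-V+V'\ge J+\bigl(2\dim W_X-\dim(W_X+hW_X)\bigr).
\]
Both terms on the right are nonnegative. Their vanishing gives the two
conclusions.
\end{proof}

For $X=Z_{2s}$ we have $T(X)=T(X')=0$ and $\dim B_{X'}=\dim E_X$.
The proposition and \eqref{eq:ranks} then give
\begin{equation}\label{eq:images}
 \res(\ker\fix)=W_X,\qquad\operatorname{im}\res=W_X\oplus E_X.
\end{equation}
Letting $s$ grow, we obtain the same identities for $X=\Lambda$.

\subsection{Lifting the top classes}

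To use the equality case, we need a lift of $\Theta_{2s}$ whose restriction
to the fixed set involves no class other than $\Theta_s$.

\begin{lemma}\label{lem:lift}
For every $s\ge1$ there is $Y\in H_K^*(\Lambda,M)$ with
$\res Y=\Theta_{2s}$ and $\fix Y=v^{s\nu}\Theta_s$.
\end{lemma}

\begin{proof}
The positive Steenrod squares vanish on $H^*(\Omega)$. For spheres this
follows from the James splitting. For $\CP^m$ and $\HP^m$, use also
$\Omega\simeq S^{d-1}\times\Omega S^{\nu+1}$. For $\OP^2$, the nonzero
groups have degrees $0$ or $7$ modulo $22$, and no two such degrees differ
by a power of two.

\emph{A class with the required fixed restriction.}
Let $i:\Omega\times\Omega\to\Lambda$ be the fiber over $(q,q)$ of
$\gamma\mapsto(\gamma(0),\gamma(\frac12))$. The involution $\tau$
interchanges its factors. The external Steenrod square
$\mathsf P(z_s)\in H^{2s\nu}_{\langle\tau\rangle}(\Omega\times\Omega)$
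restricts to $v^{s\nu}z_s$ on the diagonal. Put
\[
 Y_0=\tr_{\langle\tau\rangle}^K\,i_!\mathsf P(z_s)
 \in H_K^{2s\nu+2n}(\Lambda).
\]
The normal bundle of $i$ is the sum of $n$ trivial lines and $n$ sign
lines. On the fixed set the sign lines contribute their Euler class $v^n$.
By \eqref{eq:top}, $\fix Y_0=v^{n+s\nu}\Theta_s$. In particular $Y_0$
vanishes on $M$, and we lift it to $H_K^*(\Lambda,M)$.

The double coset formula gives $\res Y_0=\tr_1^Ri_!(z_s\times z_s)$.
The map $i$ factors through concatenation
$i':\Omega\times\Omega\to\Omega$. The normal bundle of $i'$ is trivial,
so $i'^*i'_!=0$. Also $i'^*$ is injective, because concatenation has a
homotopy unit. Hence $i'_!=0$ and $\res Y_0=0$. Thus $Y_0$ is divisible
by $v$.

\emph{Division by $v$.}
Let $l$ be the least integer such that $\fix Y=v^l\Theta_s$ for some
homogeneous $Y$. We have shown that
$|Y|\le2s\nu+2n-1<(2s+2)\nu$. By \eqref{eq:images}, we may subtract an
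element of $\ker\fix$ and assume that $b=\res Y$ lies in $E$. Minimality of
$l$ shows that $Y$ is not divisible by $v$, so $b\ne0$. Since
$\fix(wY)=0$, we have $wb\in W\cap E=0$.

The class $b$ lies in one summand $\mathcal R\xi_{2r}$. Multiplication by
$w$ is injective on $\mathcal R$ in degrees less than $n-1$, so
$|b|\ge2r\nu$. Therefore $r\le s$, and $b$ is visible on $Z_{2s}$.

\emph{The exponent.}
The involution $\tau$ fixes the critical manifold of length $2s$, whose
$K$-equivariant cohomology is thus $\mathcal R[v]$. Multiply the Thom class
of its negative bundle by $h^mw^{n-1}$, and let $Y'$ be the image in
$H_K^*(Z_{2s},M)$. Then $\res Y'=\Theta_{2s}$. The $\tau$-invariant part of
the bundle is the negative bundle at length $s$. The other part has rank
$s\nu$, and its Euler class is $v^{s\nu}$ modulo the ideal generated by
$w$ and $h$. Hence $\fix Y'=v^{s\nu}\Theta_s$.

Suppose that $l\ne s\nu$. Multiply whichever of $Y|_{Z_{2s}}$ and $Y'$ has
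lower degree by $v^{|l-s\nu|}$, and add the other. The sum lies in
$\ker\fix$, and its image under $\res$ is $b$ or $\Theta_{2s}$. This is a
nonzero element of $E_{Z_{2s}}$, contrary to \eqref{eq:images}. So
$l=s\nu$. Then $b$ has the degree of $\Theta_{2s}$ and must equal it.
\end{proof}

Write $T(k,\theta)=T(X(k,\theta))$.

\begin{corollary}\label{cor:gain}
Let $\theta$ be generic and let $Q$ be a power of two. Then
$T(Qk,\theta)\ge T(k,\theta)$. The inequality is strict if, for some $s$,
the class $\Theta_{Qs}$ is visible on $X(Qk,\theta)$ while $\Theta_s$ is
not visible on $X(k,\theta)$.
\end{corollary}

\begin{proof}
By induction it suffices to take $Q=2$. Put $X=X(2k,\theta)$, and suppose
that $T(X)=T(X')$ and that $\Theta_s$ vanishes on $X'$. The class $Y|_X$
of Lemma~\ref{lem:lift} lies in $\ker\fix$. By
Proposition~\ref{prop:doubling}, $\Theta_{2s}|_X$ lies in $W_X$, where
$h$ is injective. Since $h\Theta_{2s}=0$, we get $\Theta_{2s}|_X=0$.
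\end{proof}

\section{Local contributions of closed orbits}\label{sec:local}

In this section $N(L)$ is finite for every $L$. One closed orbit appears in
the polygon spaces of many different words. We use generating families to
see that its contribution does not depend on the word.

\subsection{Generating families and multiplicity}

A \emph{generating family} at $(x,a)\in\Sigma\times\RR$ is a germ
$A(q,q',\zeta)$ such that $\partial_\zeta A$ is a submersion and the map
\[
 (q,q',\zeta)\longmapsto
 \bigl((q,-\partial_qA),\,(q',\partial_{q'}A),\,A\bigr)
\]
identifies $\{\partial_\zeta A=0\}$ with the germ of
$\{(x',\varphi^{a'}x',a'):x'\in\Sigma\}$ at $(x',a')=(x,a)$. Any two such
germs agree after nondegenerate quadratic forms in new variables are added
and a fiberwise change of the auxiliary variables is made
\cite[Section~19]{AGV}.

Suppose that $\varphi^ax=x$ and $a\ne0$. Put
$A^\Delta(q,\zeta)=A(q,q,\zeta)$. Its critical points correspond to points
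of the orbit. The \emph{multiplicity} of $(x,a)$ is the total dimension of
\begin{equation}\label{eq:stalk}
 \varinjlim_O H^*\bigl(O,O\cap\{A^\Delta<a\}\bigr),
\end{equation}
where $O$ runs through neighborhoods of the critical point corresponding
to $x$. A quadratic summand only shifts the grading, so this number is
independent of $A$.

Polygons provide generating families. Let $\alpha=(\theta_i)$ have time
$a$, and let $e\ne0$ be a vector with entries $e_i\ge0$. The trajectory of
$x$ defines a polygon with $f_i=\theta_i$ and matching covectors. Near it,
consider the polygons with free ends in
\begin{equation}\label{eq:family}
 \mathcal P_e=\{(f_i-\theta_i)_i\in\RR e\},
 \qquad\text{with}\qquad A=\delta\textstyle\sum f_i.
\end{equation}
With the ends fixed, the only linear relation among the $df_i$ at the given
polygon is $\sum df_i=0$. As $\sum e_i\ne0$, the set $\mathcal P_e$ is a
manifold on which the end point map is a submersion. The multiplier
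calculation in Lemma~\ref{lem:deform} shows that the fiberwise critical
points of $A$ are the Reeb trajectories, and that
$dA=p'dq'-p\,dq$ at them. Linearizing that calculation shows that a solution
of the linearized equations is determined by its variation of $(x,a)$.
These solutions form a space of dimension $2n$, so $\partial_\zeta A$ is
a submersion. Thus $A$ is a generating family. The same linearization
identifies the kernel of the Hessian of $A^\Delta$ with
$\ker(d\varphi^a-1)\subset T_x\Sigma$.

\begin{lemma}\label{lem:mult}
The groups \eqref{eq:stalk} form a local system of finite rank along the
critical set. The multiplicities of $(x,a)$ and $(x,-a)$ are equal.
A nondegenerate orbit has multiplicity one, and the multiplicities of the
iterates of a prime orbit are bounded.
\end{lemma}

\begin{proof}
Put $p=-\partial_qA$ and $p'=\partial_{q'}A$. The function
$H(q',p')-H(q,p)$ vanishes where $\partial_\zeta A=0$. It therefore equals
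$\langle\partial_\zeta A,c\rangle$ for some smooth $c$. For $q=q'$ it also
equals $\langle p'-p,V\rangle$, where
\[
 V=\int_0^1\partial_pH\bigl(q,p+t(p'-p)\bigr)\,dt\ne0.
\]
Since $\partial_qA^\Delta=p'-p$, the nonvanishing vector field $(V,-c)$
preserves $A^\Delta$. In a flow box, $A^\Delta$ is thus pulled back from a
transversal, on which it has an isolated critical point. The groups
\eqref{eq:stalk} are the critical groups of that point. They are finite
dimensional \cite{GM1}, and of total dimension one in the nondegenerate
case. The germ $-A(q',q,\zeta)$ is a generating family at $(x,-a)$, and
the critical groups of a function and of its negative at an isolated
critical point are dual.

The last assertion follows the argument of Gromoll and Meyer \cite{GM2}.
Let $\ell$ be the prime period, and choose $k$ with $\ell/k<\theta_0$.
For the $j$th iterate use \eqref{eq:family} with $jk$ turns, all entries
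$\ell/k$, and $e=(1,\dots,1)$. Let $j_0$ be a common multiple of the orders
of the roots of unity in the spectrum of $d_x\varphi^\ell$, and put
$j'=\gcd(j,j_0)$. Then
$\ker(d\varphi^{j\ell}-1)=\ker(d\varphi^{j'\ell}-1)$.

Rotation of closed polygons by $j'k$ turns preserves $A^\Delta$. Its fixed
manifold is the model for the $j'$th iterate, with the function multiplied
by $j/j'$. By symmetry, the normal derivative of $A^\Delta$ vanishes along
this manifold. The kernel of the Hessian is tangent to it, so the normal
Hessian is nondegenerate. The parametrized Morse lemma shows that the $j$th
and $j'$th iterates have the same multiplicity. Only finitely many $j'$
occur.
\end{proof}

\subsection{The Morse inequality}

\begin{proposition}\label{prop:morse}
Let $\alpha,\alpha'$ be palindromes with $\theta_i<\theta_i'$ for all $i$,
whose times are regular and have the same sign. Then
$\dim H_R^*(X(\alpha'),X(\alpha))$ is at most twice the sum of the
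multiplicities of the closed orbits with period between $|a(\alpha)|$
and $|a(\alpha')|$.
\end{proposition}

\begin{proof}
Put $F=\max_i(f_i-\theta_i)/(\theta_i'-\theta_i)$. For $0\le s\le1$, the
sublevel $\{F<s\}$ is the polygon space of
$\alpha_s=(1-s)\alpha+s\alpha'$. By Lemma~\ref{lem:deform}, it suffices to
cross one of the finitely many $s$ for which $a=a(\alpha_s)$ is critical.
The relative group of this crossing is the equivariant hypercohomology of
$\{F=s\}$ with coefficients in the local cohomology complex
$\mathcal V=(\mathrm R\Gamma_{\{F\ge s\}}\F)|_{\{F=s\}}$. The stalks of
its cohomology sheaves are $\varinjlim H^*(O,O\cap\{F<s\})$.

Let $u_i$ be $f_i$ minus the $i$th entry of $\alpha_s$. If some vector
strictly decreases every $u_i$ vanishing at a point, a flow box shows that
the stalk there is zero. As in Lemma~\ref{lem:deform}, the remaining points
have all $u_i=0$ and $\sum du_i=0$. They correspond bijectively to the fixed
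points of $\varphi^a$ in $\Sigma$, with $\rho$ acting as $\iota$. No orbit
is invariant under $\iota$, since $\iota x=\varphi^tx$ would make
$\varphi^{t/2}x$ a fixed point of $\iota$. So $\mathcal V$ is supported on
finitely many circles, interchanged in pairs. Each pair contributes the
ordinary hypercohomology of one circle.

Near a point of such a circle, the $u_i$ with $i\ge2$ are part of a
coordinate system, and $u_1$ strictly decreases in each of them. In a
coordinate box, $\{F<s\}$ is the interior of the manifold with corners
$\{u_1<0,\ u_i\le0\ (i\ge2)\}$. Scaling these coordinates to zero retracts
the latter onto $\{u_1<0,\ u_i=0\ (i\ge2)\}$. Restriction maps therefore
identify the cohomology sheaves of $\mathcal V$ with the groups
\eqref{eq:stalk} for the family \eqref{eq:family} with $e=(1,0,\dots,0)$.
By Lemma~\ref{lem:mult}, these are local systems whose total rank is the
multiplicity. The hypercohomology of the circle has at most twice this
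dimension.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Accumulating the gain}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Take $\eta<\mu$ from Lemma~\ref{lem:strict}. Let $k$ be large and even, and
let $r\ge1$ be an integer with $(r+1)\mu+\eta\le k\theta_1$. Note that
$r+1<k/2$. We claim that, for some $r'\in\{\pm r,\pm(r+1)\}$,
\begin{equation}\label{eq:delay}
 \Theta_{k+r'}\text{ is not visible on }X(k,\theta)
 \text{ when }k\theta\le r'\mu+\eta.
\end{equation}
Otherwise \eqref{eq:visible} shows that $y^{k+r'}$ is visible in
$\Omega_q(k,(r'\mu+\eta)/k)$ for all four $r'$ and all $q$. Concatenating
the words for $r+1$ and $-r$, and those for $r$ and $-r-1$, gives a pair
$\alpha_\pm$ excluded by Lemma~\ref{lem:strict}.

Let $\theta$ be generic with $r'\mu+\eta/2<k\theta<r'\mu+\eta$. Then
\[
 \chi Qk-|\Theta_{Q(k+r')}|=\nu\kappa Q(k\theta-r'\mu)-n
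 >\tfrac12\nu\kappa Q\eta-n.
\]
If $Q$ is a sufficiently large power of two, independent of $k$ and $r$,
Proposition~\ref{prop:free}(1) makes $\Theta_{Q(k+r')}$ visible on
$X(Qk,\theta)$. By \eqref{eq:delay} and Corollary~\ref{cor:gain},
\begin{equation}\label{eq:step}
 T(Qk,\theta)\ge T(k,\theta)+1.
\end{equation}

Put $\widetilde T(k,\theta)=T(k,\theta)+T(k,-\theta)$. Fix a large even
$k_0$ with $b=k_0\theta_1>4\mu$, and then take $Q\ge4b/\eta$. For $i\ge0$,
divide $(0,\theta_1)$ into $Q^i$ equal intervals. Multiplication by
$k=k_0Q^i$ takes each of them to an interval of length $b$, which contains
$[r\mu-\eta,(r+1)\mu+\eta]$ for some $r\ge1$. By \eqref{eq:step}, on at
least one of the $Q$ equal parts of each interval we have
\[
 \widetilde T(k_0Q^{i+1},\theta)\ge\widetilde T(k_0Q^i,\theta)+1
\]
almost everywhere. Select exactly one such part in each interval. For
$\theta$ uniform in $(0,\theta_1)$, the events of lying in a selected part
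at stages $i=0,1,\dots$ are independent, with probability $1/Q$. Since
$\widetilde T$ does not decrease at any stage, Chernoff's inequality gives
\begin{equation}\label{eq:chernoff}
 \widetilde T(k_0Q^l,\theta)\ge\frac l{2Q}
 \qquad\text{with probability at least }1-e^{-l/(8Q)}.
\end{equation}

Let $\mathfrak m(a)$ be the sum of the multiplicities of the closed orbits
with period in $[a-D,a+D]$. By Proposition~\ref{prop:free}(2) and the exact
sequence of a triple,
$T(k,\theta)\le\dim H^R_*(X(\alpha),X(k,\theta))$, and likewise for
$-\theta$. Proposition~\ref{prop:morse} then gives
$\widetilde T(k,\theta)\le4\mathfrak m(k\theta)$ when $k\theta>D$.
By \eqref{eq:chernoff}, $\mathfrak m(a)\ge l/(8Q)$ for all $a\in(0,bQ^l)$
outside a set of measure at most $bQ^le^{-l/(8Q)}+D$. Taking the least $l$
with $bQ^l\ge L$ proves (1).

Each closed orbit contributes at most $2D$ times its multiplicity to
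$\int_0^{L-D}\mathfrak m(a)\,da$. This proves (2), after $c$ is decreased.
In the nondegenerate case the count in (2) is
$\sum_{\ell_i\le L}\lfloor L/\ell_i\rfloor$. Hence
\[
 c\log L\le\sum_{\ell_i\le L}\frac1{\ell_i}
 =\frac{N(L)}L+\int_0^L\frac{N(t)}{t^2}\,dt,
\]
which proves (3).
\end{proof}

\subsection{Removing the multiplicities}

Different degenerate orbits may have arbitrarily large multiplicities.
To count distinct orbits, we show that the iterates of a few long orbits
miss many intervals altogether.

\begin{lemma}\label{lem:gaps}
Let $D,N\ge1$ be integers, let $\ell_1,\dots,\ell_N>2D+2$, and put
$\varepsilon=1/(2N(2D+1))$. For $L>0$, the set of $a\in[0,L+D+1]$ such that
$[a-D,a+D]$ contains no integer multiple of any $\ell_i$ has measure at
least $L\varepsilon^N/4$.
\end{lemma}

\begin{proof}
Let $\phi(t)=\max(0,1-|t|)$ and
$\phi_i(t)=\sum_{j\in\mathbb Z}\phi(t-j\ell_i)$. Then $0\le\phi_i\le1$,
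and $\phi_i$ has nonnegative summable Fourier coefficients. Let $\mathbb E$
be expectation for the density $L^{-1}\phi(t/L)$, whose Fourier transform
is nonnegative. For $J\subset\{1,\dots,N\}$ put
$\Phi_J=\prod_{i\in J}\phi_i$. Expansion in Fourier series gives
\[
 \mathbb E[\Phi_J(t)\phi_i(t+s)]\le\mathbb E[\Phi_J(t)\phi_i(t)]
 \qquad(s\in\RR).
\]
Choose $J$ to maximize $\varepsilon^{-|J|}\mathbb E\Phi_J$. Then
$\mathbb E\Phi_J\ge\varepsilon^N$, and
$\mathbb E[\Phi_J\phi_i]\le\varepsilon\,\mathbb E\Phi_J$ for $i\notin J$.

If $[t+1,t+2D+1]$ contains a multiple of $\ell_i$, then
$\sum_{s=1}^{2D+1}\phi_i(t+s)\ge1$. The $t$ for which this happens with
some $i\notin J$ therefore contribute at most half of $\mathbb E\Phi_J$.
If $i\in J$ and $\Phi_J(t)>0$, a multiple of $\ell_i$ lies in $(t-1,t+1)$,
so none lies in $[t+1,t+2D+1]$. Thus the interval contains no multiple at
all with probability at least $\varepsilon^N/2$. Since the density is at
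most $1/L$, these $t\in[-L,L]$ have Lebesgue measure at least
$L\varepsilon^N/2$. Put $a=t+D+1$ and use the symmetry $a\mapsto-a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $N(L)$ is always finite. Let $D$ be the integer used
above, and let $L$ be large. Apply Lemma~\ref{lem:gaps} to the periods in
$(2D+2,3L]$ of prime orbits, adding one arbitrary number if there are none.
The list has length $N\le N(3L)+1$.

For each $a$ given by the lemma, every closed orbit with period in
$[a-D,a+D]$ is an iterate of one of the finitely many prime orbits of
period at most $2D+2$. By Lemma~\ref{lem:mult}, $\mathfrak m(a)$ is then
bounded independently of $a$ and $L$. For large $L$, all these $a$ lie in
the exceptional set of Theorem~\ref{thm:growth}(1) for $2L$. Hence
\[
 \tfrac14L\bigl(2N(2D+1)\bigr)^{-N}\le(2L)^{1-c}.
\]
Taking logarithms gives $N\log(CN)\ge c\log L-C$. Thus
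$N(3L)\ge c'\log L/\log\log L$ for some $c'>0$ and all large $L$.
\end{proof}

\end{document}
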